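\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Random Deterministic Finite Automata are Hard to Learn}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Q(n,r)$ be a uniformly random deterministic finite automaton with $n$ states and $r\ge 2$ letters. We prove that PAC learning $Q(n,r)$ is as hard as PAC learning an arbitrary automaton: a polynomial-time algorithm that weakly learns a positive fraction of all automata yields one that learns them all. Learning random automata is therefore as hard as inverting RSA, and is NP-hard if the hypothesis must be an automaton. Assuming the existence of local pseudorandom generators, we also construct a single explicit distribution on words under which almost every automaton is hard to learn. Finally, we show unconditionally that learning $Q(n,r)$ from statistical queries has complexity $2^{\Omega(n)}$.
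\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A \emph{deterministic finite automaton} (DFA) $Q$ over an alphabet $\Sigma$ has a finite set of states, an initial state $s$, a transition $x\mapsto x\sigma$ for each state $x$ and letter $\sigma$, and a label $B(x)\in\{0,1\}$ for each state. We write $xw$ for the state reached from $x$ by reading the word $w$, and set $Q[w]=B(sw)$. Let $Q(n,r)$ be the DFA with states $[n]=\{1,\ldots,n\}$ and $r$ letters in which all transitions and labels are independent and uniform. By symmetry we may take $s=1$. The transitions form the random $r$-out digraph, whose diameter and stationary distribution were studied by Addario-Berry, Balle and Perarnau~\cite{ABP} with a view to learning $Q(n,r)$.

In Valiant's PAC model~\cite{Valiant}, an algorithm receives independent examples $(w,Q[w])$, where $w$ has some law $\mu$. It outputs a hypothesis $h$, which may be any Boolean circuit. The \emph{error} of $h$ is $\mu\{w:h(w)\ne Q[w]\}$. Say that an algorithm \emph{learns} a DFA $Q$ with at most $n$ states if, for all $m$ and $\eps>0$ and every law $\mu$ on words of length at most $m$, on input $n,m,\eps$ it achieves error at most $\eps$ with probability at least $1/2$. It \emph{weakly learns} $Q$ if this holds for $\eps=1/2-1/p(n,m)$, where $p$ is a fixed polynomial. Polynomial time means polynomial in $n$, $m$ and $1/\eps$.

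Kearns and Valiant~\cite{KV} showed that no polynomial-time algorithm weakly learns all DFAs, under standard cryptographic assumptions. Their automata are highly structured, and it has been a long-standing question whether \emph{most} automata can be learned. Angluin, Eisenstat, Kontorovich and Reyzin~\cite{AEKR} ruled out algorithms that use only statistical queries. For general algorithms, proving hardness has remained open; see~\cite{FR} and~\cite[Appendix A]{GFNL}. In the other direction, Cheng~\cite{Cheng} recently gave a polynomial-time algorithm for learning random automata from uniformly random words.

Our first result settles the question. The average case is no easier than the worst case.

\begin{theorem}\label{thm:main}
Fix $r\ge2$. Suppose that a polynomial-time algorithm $\cA$ satisfies
\[
\liminf_{n\to\infty}\Pr(\cA\text{ weakly learns }Q(n,r))>0 .
\]
Then some polynomial-time algorithm learns every DFA with $r$ letters. If the assumption holds with ``learns'' in place of ``weakly learns'', and the hypotheses of $\cA$ are DFAs, then the hypotheses of the new algorithm are also DFAs.
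\end{theorem}

\begin{corollary}\label{cor:main}
If a polynomial-time algorithm weakly learns $Q(n,r)$ with probability bounded away from zero, then RSA can be inverted and Blum integers can be factored in randomized polynomial time. If one learns $Q(n,r)$ with probability bounded away from zero and outputs DFAs, then $\mathrm{NP}=\mathrm{RP}$.
\end{corollary}

The PAC model allows the law of the examples to depend on the automaton, and the proof of Theorem~\ref{thm:main} uses this freedom. In view of the uniform case, one might expect every law that is fixed in advance to be easy. Our second result shows that this is false, under a standard assumption recalled in Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:fixed}
There are explicit laws $\mu_n$ on words of length $O(n^4)$, which can be sampled in polynomial time, with the following property. Assume that local pseudorandom generators with polynomial stretch exist. Then for every $r\ge2$, every polynomial-time algorithm that receives examples from $\mu_n$ labelled by $Q(n,r)$ has error greater than $1/\log^2 n$ with high probability.
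\end{theorem}

Our third result needs no assumption. A \emph{statistical query} of tolerance $\tau$ is a function $\chi:\Sigma^*\times\{0,1\}\to[-1,1]$. It may be answered by any number within $\tau$ of the mean of $\chi(w,Q[w])$ under $\mu$, and the algorithm must succeed for all such answers~\cite{Kearns}.

\begin{theorem}\label{thm:sq}
For all $r\ge2$ and $\delta>0$ there is $c>0$ such that the following holds for large $n$. Let $\cA$ make at most $2^{cn}$ statistical queries of tolerance $2^{-cn}$. Then with probability at least $1-\delta$ over $Q(n,r)$, there is a law on words of length at most $n^5$ under which $\cA$ does not achieve error at most $1/2-2^{-cn}$ with probability $1/2$.
\end{theorem}

\noindent{\bf Remarks.}
\begin{itemize}
\item The reduction behind Theorem~\ref{thm:main} simply replaces each letter by a long random word. We show that after this substitution, the examples of \emph{any} small automaton are, up to vanishing total variation error, those of a uniformly random larger automaton.
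\item Testing every automaton takes $2^{O(n\log n)}$ queries, so the exponent in Theorem~\ref{thm:sq} is optimal up to a logarithmic factor.
\item Theorem~\ref{thm:sq} comes from a reduction that applies to all algorithms. Proposition~\ref{prop:key} shows that a random automaton can evaluate any shallow circuit on a hidden key of $\Omega(n)$ bits. Thus exponential hardness of learning any class evaluated in polylogarithmic depth transfers to $Q(n,r)$.
\item We do not know whether $1/\log^2n$ can be replaced by a constant in Theorem~\ref{thm:fixed}, or whether that theorem follows from a worst-case assumption.
\end{itemize}

\textbf{Outline.} Section~\ref{sec:related} reviews earlier work, and Section~\ref{sec:prelim} collects notation and the results we quote. In Section~\ref{sec:reduction} we deduce Theorem~\ref{thm:main} from a coupling, which is constructed in Section~\ref{sec:plant}. Section~\ref{sec:maps} contains estimates on random maps, and Section~\ref{sec:fixed} uses them to prove Theorem~\ref{thm:fixed}. Theorem~\ref{thm:sq} is proved in Section~\ref{sec:key}.

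\section{Motivation and Related Work}\label{sec:related}

\subsection{Learning random automata}

The hope that typical automata are easier to infer than the worst ones goes back to Trakhtenbrot and Barzdin~\cite{TB}, and was supported by the experiments of Lang~\cite{Lang}. Freund et al.~\cite{Freund} showed how to learn automata with arbitrary transitions and random labels, when the learner sees the label after each step of a random walk. Angluin and Chen~\cite{AC} learned $Q(n,r)$ from uniform words when the final state is revealed. Whether the label alone suffices for uniform words was asked in~\cite{ABP,FR}, and is the subject of~\cite{Cheng}.

These positive results all concern very special sources of examples. Theorems~\ref{thm:main} and~\ref{thm:fixed} show that some restriction on the source is necessary. It is not enough that the source be known, efficiently samplable and independent of the target. The same conclusions hold for PAC learning of automata with arbitrary transitions and random labels, since a learner for that model also learns $Q(n,r)$.

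The known computational lower bounds concern specially built automata. Besides~\cite{KV}, they include the NP-hardness results of Pitt and Warmuth~\cite{PW} and of Chalermsook, Laekhanukit and Nanongkai~\cite{CLN}. Daniely and Vardi~\cite{DV} proved hardness of worst-case automata under the uniform law, from the assumption that we use in Theorem~\ref{thm:fixed}. The closest result to ours is that of~\cite{AEKR}, where parities are embedded in a random automaton by a suitable choice of the law of the examples. This gives a superpolynomial bound for statistical queries. It gives no bound for general algorithms, because parities can be learned by Gaussian elimination.

\subsection{Relation to earlier techniques}

We follow~\cite{AEKR} in using the examples to steer a random automaton through a chosen computation. To obtain a computational reduction, we must produce these examples efficiently and without knowing the target. For Theorem~\ref{thm:main} we choose the words first and plant the target afterwards. A second moment calculation shows that the planting cannot be detected, in the spirit of ``quiet planting'' for constraint satisfaction~\cite{ACO,KZ}.

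For Theorem~\ref{thm:fixed} nothing can be planted. We start from the nested powers that Nicaud~\cite{Nicaud} used to shrink the image of a random automaton, and obtain many independent random maps on three states. The signs of those maps that happen to be bijections form a secret key. We compute with them using Barrington's programs of width three~\cite{Bar3}. The other maps could leak the key, and we append a word that erases the computation whenever one of them has been used.

Theorem~\ref{thm:sq} combines Barrington's theorem~\cite{Bar5} with a one-time pad over the symmetric group, which is stored in the transitions of the automaton.

\section{Notation and preliminaries}\label{sec:prelim}

We write whp for ``with probability tending to $1$ as $n\to\infty$''. Logarithms are natural unless a base is shown, and $(x)_j=x(x-1)\cdots(x-j+1)$. We fix two letters $a,b\in\Sigma$; all words that we construct use only these. Maps act on the right, so $fg$ means $f$ followed by $g$.

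Let $\nu$ be a probability measure on a finite set $R$. We write $\kappa(\nu)=\sum_x\nu(x)^2$, and $\nu g$ for the image of $\nu$ under a map $g$. A \emph{$\nu$-map} is a random map $R\to R$ whose values are independent with law $\nu$.

\subsection{Learning and complexity}

We use the following known results.

\begin{fact}\label{fact:learn}
Consider DFAs over a fixed alphabet with at least two letters.
\begin{enumerate}
\item[(i)] If all DFAs can be weakly learned in polynomial time, then they can be learned in polynomial time~\cite{Schapire}.
\item[(ii)] In that case RSA can be inverted and Blum integers can be factored in randomized polynomial time~\cite{KV}.
\item[(iii)] If all DFAs can be learned in polynomial time with DFAs as hypotheses, then $\mathrm{NP}=\mathrm{RP}$~\cite{CLN}.
\end{enumerate}
\end{fact}

Our circuits have AND and OR gates of fan-in two, and negations do not count towards the depth.

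\begin{fact}[Barrington~\cite{Bar5}]\label{fact:bar}
Fix a $5$-cycle $\gamma\in S_5$. Given a circuit $C$ of depth $d$ with inputs $\xi_1,\ldots,\xi_N$, one can compute in time polynomial in $|C|$ and $4^d$ a product of $O(4^d)$ factors, each a constant element of $S_5$ or of the form $\gamma^{\xi_i}$, which equals $\gamma^{C(\xi)}$ for all $\xi\in\{0,1\}^N$.
\end{fact}

\subsection{Local pseudorandom generators}

A \emph{predicate} of arity $k\ge1$ is a function $P:\{\pm1\}^k\to\{0,1\}$. For $\xi\in\{\pm1\}^N$ and a tuple $S=(i_1,\ldots,i_k)$, let $\xi_S=(\xi_{i_1},\ldots,\xi_{i_k})$. The hypothesis of Theorem~\ref{thm:fixed} is the following. It originates with Goldreich~\cite{Goldreich}, and we use the form in~\cite{DV}.

\begin{assumption}\label{ass:prg}
For every $t>1$ there is a predicate $P$, of some arity $k$, with the following property. Let $\xi\in\{\pm1\}^N$ be uniform, let $(S_j,\,j\le N^t)$ be independent uniform $k$-tuples of distinct elements of $[N]$, and let $(Y_j,\,j\le N^t)$ be independent fair bits. For every randomized polynomial-time algorithm and all large $N$, the probabilities of accepting $(S_j,P(\xi_{S_j}))_j$ and of accepting $(S_j,Y_j)_j$ differ by at most $1/3$.
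\end{assumption}

\section{Theorem~\ref{thm:main}: the reduction}\label{sec:reduction}

Given $n$ and $k\le n^{1/10}$, set
\begin{equation}\label{eq:par}
h=\lceil 5k\log_2n\rceil,\qquad \ell=2h,\qquad L=\ell(\lceil\log_2k\rceil+1).
\end{equation}
Let $u=(u_0,u_a,u_b)$ consist of three independent words in $\{a,b\}^L$, uniform subject to $u_a$ beginning with $a$ and $u_b$ beginning with $b$. For $w=\sigma_1\cdots\sigma_t\in\{a,b\}^*$ define
\[
\phi(w)=u_0u_{\sigma_1}\cdots u_{\sigma_t}.
\]
The law of $\phi$ depends only on $n$ and $k$.

\begin{proposition}\label{prop:couple}
For every DFA $M$ over $\{a,b\}$ with at most $k$ states, there is a coupling of $\phi$ and $Q=Q(n,r)$ such that
\[
\Pr\big(Q[\phi(w)]=M[w]\text{ for all }w\in\{a,b\}^*\big)=1-o(1),
\]
uniformly over $k\le n^{1/10}$ and $M$.
\end{proposition}

We prove the proposition in Section~\ref{sec:plant}.

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}]
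Encoding letters as binary blocks multiplies the number of states by at most $2r$, so we may assume that the unknown target $M$ has alphabet $\{a,b\}$ and at most $k$ states. Choose $\delta>0$ smaller than the limit inferior in the theorem. Let $n=\max(k^{10},n_0)$, where $n_0$ is a large constant.

Sample $\phi$. Convert each example $(w,M[w])$ into $(\phi(w),M[w])$, and run $\cA$ on the converted examples, stopping it if it exceeds its time bound. If it returns $g$, return $g\circ\phi$. This takes polynomial time.

For the analysis, use the coupling of Proposition~\ref{prop:couple}. With probability at least $\delta/2$, the automaton $Q$ is weakly learned by $\cA$ and satisfies $Q[\phi(\cdot)]=M[\cdot]$. Condition on such a pair $(\phi,Q)$. If the original words have law $\mu$, then $\cA$ receives independent words with law $\mu\circ\phi^{-1}$, labelled by $Q$. The error of $g$ under this law equals the error of $g\circ\phi$ under $\mu$. So with probability at least $\delta/4$ we beat error $1/2$ by an inverse polynomial. Repeating $O(1/\delta)$ times and keeping the hypothesis that does best on a fresh sample gives a weak learner for all DFAs. Fact~\ref{fact:learn}(i) now proves the first assertion.

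For the second, run the same procedure with accuracy $\eps/2$; no boosting is needed. If $g$ is a DFA with initial state $s'$, then $g\circ\phi$ is a DFA on the same states, with initial state $s'u_0$ and transitions $x\mapsto xu_\sigma$. The binary encoding is undone in the same way. The corollary follows from parts (ii) and (iii) of Fact~\ref{fact:learn}.
\end{proof}

\section{Planting an automaton}\label{sec:plant}

Delete the states of $M$ that cannot be reached from its initial state, and call the others $0,\ldots,k'-1$, where $k'\le k$. We first build a digraph $H_u$ with edges labelled by letters, which behaves like $M$ on the words $\phi(w)$.

The states of $M$ are vertices of $H_u$, called \emph{hubs}. For each hub $i$ and $\sigma\in\{a,b\}$, there is a path of length $L$ from $i$ to the hub $i\sigma$, labelled by $u_\sigma$. Its vertex at depth $d$, for $0<d<L$, is
\[
\big(\sigma,\ i\sigma,\ \lfloor i/2^{\lfloor d/\ell\rfloor}\rfloor,\ d\big).
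\]
Thus paths with the same letter and the same end merge in pairs at depths divisible by $\ell$, and they share their edges from then on. They have all merged by depth $L-\ell$. Finally, add a path labelled $u_0$ from a new vertex, the \emph{source}, to the initial state of $M$.

Call the source, the hubs and the other vertices at depths divisible by $\ell$ \emph{joints}. They divide $H_u$ into directed paths of length $\ell$, which we call \emph{segments}. All in-degrees are at most three. Each hub has two outgoing edges, with different labels, and every other vertex has one. The numbers $v$ of vertices and $e$ of edges do not depend on $u$, and satisfy
\[
v=O(k^2\log^2n),\qquad e=v+k'.
\]

A \emph{copy} of $H_u$ in $Q$ is an injection $\iota:V(H_u)\to[n]$ that sends the source to $s$, sends each labelled edge to a transition with that label, and sends each hub to a state with the same label as in $M$. If $Q$ contains a copy, then $Q[\phi(w)]=M[w]$ for all $w$. There is at most one copy, because every vertex can be reached from the source. Hence for each $u$, the probability that $Q(n,r)$ contains a copy is
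\begin{equation}\label{eq:p}
p=(n-1)_{v-1}\,n^{-e}\,2^{-k'}=(1+O(v^2/n))\,\bar p,\qquad\text{where }\ \bar p=n^{v-1-e}\,2^{-k'}.
\end{equation}

Define the \emph{planted automaton} $Q^*$ by sampling $u$, and then sampling $Q(n,r)$ conditioned to contain a copy of $H_u$. Equivalently, choose $\iota$ uniformly, impose the transitions and labels that it requires, and choose all others uniformly. Proposition~\ref{prop:couple} follows from the next lemma, by coupling $Q^*$ with $Q(n,r)$.

\begin{lemma}\label{lem:quiet}
The total variation distance between the laws of $Q^*$ and $Q(n,r)$ is $o(1)$, uniformly over $k\le n^{1/10}$ and $M$.
\end{lemma}

\begin{proof}
Let $A_u$ be the event that $Q(n,r)$ contains a copy of $H_u$. The density of the law of $Q^*$ with respect to that of $Q(n,r)$ is $\Lambda=p^{-1}\E_u\mathbf 1_{A_u}$. By the Cauchy--Schwarz inequality, it suffices to show that
\begin{equation}\label{eq:second}
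\E\Lambda^2=p^{-2}\,\E_{u,u'}\Pr(A_u\cap A_{u'})\le1+o(1),
\end{equation}
where $u'$ is an independent copy of $u$.

Call $(u,u')$ \emph{bad} if a word of $u$ and a word of $u'$ have a common factor of length $h$. This has probability at most $9L^22^{1-h}$. Since $\Pr(A_u\cap A_{u'})\le p$, bad pairs contribute to~\eqref{eq:second} at most
\[
9L^22^{1-h}/p=O\big(L^2n^{-5k}n^{k+1}2^k\big)=o(1).
\]

Now fix a pair that is not bad, and consider copies $\iota$ of $H_u$ and $\iota'$ of $H_{u'}$ in the same automaton. Their \emph{overlap} $K$ has as vertices the pairs $(x,x')$ with $\iota(x)=\iota'(x')$, and as edges the transitions used by both copies. We view $K$ as a subgraph of both $H_u$ and $H_{u'}$.

No segment of $H_u$ lies entirely in $K$. Indeed, it would be a path of length $2h$ in $H_{u'}$ with at most one interior joint, and so would share $h$ consecutive edges with a segment of $H_{u'}$. Therefore each component of $K$ is a tree containing at most one joint of $H_u$. It consists of a centre and at most five legs, each a directed path of length less than $\ell$ into or out of the centre. There are at most $v^2$ choices for the centre. Each leg has at most $\ell$ possible lengths, and then at most three possible routes in $H_{u'}$. So the number of possible components is at most
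\[
\Delta=v^2(3\ell)^5=O(k^9\log^9n)=o(n).
\]

One component contains the two sources. Since transitions are deterministic, it is exactly the path labelled by the longest common prefix of $u_0$ and $u_0'$. Suppose there are $j$ other components. Then there are at most $\Delta^j$ choices for $K$, and $|V(K)|-|E(K)|=j+1$. At most $n^{2v-|V(K)|-1}$ pairs $(\iota,\iota')$ have overlap $K$. Each prescribes $2e-|E(K)|$ transitions and at least $2k'-j$ labels. Thus $K$ contributes to $\Pr(A_u\cap A_{u'})$ at most
\[
n^{2v-|V(K)|-1}\,n^{-2e+|E(K)|}\,2^{-2k'+j}=\bar p^{\,2}(2/n)^j .
\]
Summing over $K$ and using~\eqref{eq:p}, we obtain
\[
\Pr(A_u\cap A_{u'})\le\bar p^{\,2}\sum_{j\ge0}(2\Delta/n)^j=(1+o(1))p^2 .
\]
This proves~\eqref{eq:second}.
\end{proof}

\section{Random maps: technical lemmas}\label{sec:maps}

In this section we find fixed words that act like independent random maps on a small set of states. The first lemma describes the effect of taking a high power of a random map.

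\begin{lemma}\label{lem:power}
Let $\nu$ be a probability measure on a set $R$ of size $q\le n$, and let $g$ be a $\nu$-map. The set $Rg^n$ of cyclic points, and the orbit of any given point, have expected size at most $4\sqrt q$. Moreover,
\[
\E\,\kappa(\nu g^n)\le4\sqrt q\,(2+\log q)\,\kappa(\nu).
\]
\end{lemma}

\begin{proof}
Let $p_t$ be the probability that $t$ independent samples from $\nu$ are distinct. By Maclaurin's inequality, $p_t\le(q)_t/q^t\le e^{-t(t-1)/2q}$. Hence $\theta:=\sum_{t\ge0}p_t\le4\sqrt q$. The orbit of a given point has expected size at most $\theta$. A point $y$ lies on a cycle of length $t+1$ with probability at most $p_t\nu(y)$, so $\E|Rg^n|\le\theta$.

Let $X,Y$ have law $\nu$, independently of each other and of $g$. Then $\E\kappa(\nu g^n)=\Pr(Xg^n=Yg^n)$. Let $O$ be the orbit of $X$, and let $c$ be the length of its cycle. We may generate $O$ from independent samples $X_0,X_1,\ldots$, stopping at the first repetition. The event that $X_0,\ldots,X_{t-1}$ are distinct is independent of $(X_t,X_{t+j})$. Summing over $t$ gives
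\[
\E\,\nu(O)\le\theta\kappa(\nu),\qquad \Pr(c=j)\le\theta\kappa(\nu)\quad(1\le j\le q).
\]

Condition on $X$ and its orbit. Let $\pi_t$ be the probability that $Y,Yg,\ldots,Yg^{t-1}$ are distinct and avoid $O$. The orbit of $Y$ first enters $O$ at time $t$ and at the point $y$ with probability $\pi_t\nu(y)$. In particular, $\nu(O)\sum_t\pi_t\le1$. For each $y$, the equality $Xg^n=Yg^n$ determines $t$ modulo $c$. As $\pi_t$ is non-increasing, its sum over a residue class is at most $1+c^{-1}\sum_t\pi_t$. So the conditional probability that $Xg^n=Yg^n$ is at most $\nu(O)+1/c$. Taking expectations completes the proof.
\end{proof}

Let $I=\lfloor n^{1/5}\rfloor$. Following Nicaud~\cite{Nicaud}, we take powers three times. Define the words
\[
G=a^n(ba^n)^n,\qquad F_i=b^{i+2}G\quad(0\le i\le I),
\]
and
\begin{equation}\label{eq:virtual}
y_0=GF_0^n,\qquad y_i=F_iF_0^n\quad(1\le i\le I).
\end{equation}
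The words $y_i$ have length $O(n^3)$.

\begin{proposition}\label{prop:virtual}
One can sample in polynomial time a set $R\subset[n]$, a probability measure $\nu$ on $R$, a point $s_0\in R$, and maps $f_1,\ldots,f_I$ that are independent $\nu$-maps given $(R,\nu,s_0)$, with the following property. They can be coupled with the transitions of $Q(n,r)$ so that whp
\begin{equation}\label{eq:small}
|R|\le n^{1/7},\qquad \kappa(\nu)\le n^{-1/9},
\end{equation}
$sy_0=s_0$, and $xy_i=xf_i$ for all $x\in R$ and $1\le i\le I$.
\end{proposition}

\begin{proof}
Let $U$ be uniform on $[n]$. Reveal the letter $a$, let $R_1=[n]a^n$, and let $\nu_1$ be the law of $Ua^n$. Next reveal $b$ on $R_1$. The word $ba^n$ acts on $R_1$ as a $\nu_1$-map $g$. The action of $G$ on all of $[n]$ is now determined. Its image is $R_2=R_1g^n$, and $UG$ has law $\nu_2=\nu_1g^n$.

Take independent uniform states $U_{x,i}$ for $x\in R_2$ and $0\le i\le I$. The maps $\bar F_i:x\mapsto U_{x,i}G$ are independent $\nu_2$-maps on $R_2$. Set
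\[
R=R_2\bar F_0^n,\qquad \nu=\nu_2\bar F_0^n,\qquad s_0=sG\bar F_0^n,
\]
and let $f_i$ be the restriction of $\bar F_i\bar F_0^n$ to $R$. These are conditionally independent $\nu$-maps. Apply Lemma~\ref{lem:power} and Markov's inequality three times. Whp the sizes of $R_1,R_2,R$ are at most $n^{1/2+o(1)}$, $n^{1/4+o(1)}$, $n^{1/8+o(1)}$, and $\kappa(\nu_1),\kappa(\nu_2),\kappa(\nu)$ are at most $n^{-1/2+o(1)}$, $n^{-1/4+o(1)}$, $n^{-1/8+o(1)}$. This gives~\eqref{eq:small}.

It remains to arrange that whp $xb^{i+2}=U_{x,i}$ for all $x$ and $i$. The states $xb$, for $x\in R_2$, are distinct because $g$ is injective on $R_2$. We claim that whp they avoid $R_1$. If $x\in R_2$ and $xb=y\in R_1$, then the $g$-orbit of $ya^n$ contains $x$. Whether it does so is independent of the value $xb$. So given $a$, the expected number of such pairs $(x,y)$ is at most $4|R_1|^{3/2}/n$ by Lemma~\ref{lem:power}, which proves the claim.

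Now follow the letter $b$ for $I+1$ further steps from each of these states, using the $U_{x,i}$ as the values of the unrevealed transitions. This succeeds unless we hit $R_1$ or a state already seen. The conditional probability of that is at most
\[
|R_2|(I+1)\cdot\frac{|R_1|+|R_2|(I+2)}{n}\le n^{-1/20+o(1)}.\qedhere
\]
\end{proof}

Composing about $1/\kappa(\nu)$ of these maps leaves a bounded number of points. We need exactly three, none of which has small mass.

\begin{lemma}\label{lem:three}
There is an absolute constant $c_0>0$ such that the following holds for large $n$. Suppose that $(R,\nu)$ satisfies~\eqref{eq:small}, and that $1/100<T\kappa(\nu)\le1/50$. Let $h_1,\ldots,h_T,f$ be independent $\nu$-maps, and put $H=h_1\cdots h_T$ and $\rho=HfH$. With probability at least $c_0$, the set $R\rho$ has exactly three points, each of $\nu\rho$-mass at least $c_0$.
\end{lemma}

\begin{proof}
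Write $\kappa=\kappa(\nu)$ and $J=10^5$. A $\nu$-map reduces the size of a set of $j$ points by at least $\binom j2\kappa-\binom j3\kappa^{3/2}$ in expectation, by Bonferroni's inequality. For $2\le j\le\kappa^{-1/2}$ this is at least $j^2\kappa/6$. Splitting larger sets into groups of size $\lfloor\kappa^{-1/2}\rfloor$, we see that for all $j\ge2$ the expected reduction is at least
\[
d(j)=\min(j^2\kappa,\,j\sqrt\kappa)/24 .
\]
Let $\Phi(j)=\sum_{i=1}^j1/d(\max(i,J))$. Since $d$ is increasing, $\Phi(|Rh_1\cdots h_t|)$ decreases by at least $1$ in conditional expectation at each step, as long as the set has more than $J$ points. The expected time to reach at most $J$ points is therefore at most
\[
\Phi(|R|)\le\frac{48}{J\kappa}+O(\kappa^{-1/2}\log n)\le \frac T4 .
\]
Hence $|RH|\le J$ with probability at least $3/4$.

Two independent samples from $\nu$ have the same image under $H$ with probability at most $(T+1)\kappa\le1/40$. So $\kappa(\nu H)\le1/9$ with probability at least $3/4$. When both events occur, every atom of $\nu H$ has mass at most $1/3$, and the three largest atoms $x_1,x_2,x_3$ have mass at least $1/(3J)$.

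Given such an $H$, the values of $fH$ on $RH$ are independent with law $\nu H$. With probability at least $(3J)^{-J}$, this map fixes $x_1,x_2,x_3$ and sends the rest of $RH$ to $x_1$. Then $\rho$ is as required, with $c_0=(3J)^{-J}/2$.
\end{proof}

\section{A Fixed Hard Distribution}\label{sec:fixed}

\subsection{Computing with three states}

Every permutation of $\F_3$ has the form $x\mapsto\xi x+t$ with $\xi\in\{\pm1\}$, and we call $\xi$ its \emph{sign}. The next lemma evaluates a predicate on the signs of $k$ maps, and reveals nothing about the signs if one of the maps is not a bijection.

\begin{lemma}\label{lem:gadget}
For every predicate $P$ of arity $k$ there is a word $W_P(\alpha,z_1,\ldots,z_k)$ of length $O(k2^k)$ with the following property. Let $\alpha$ act on $\F_3$ as $x\mapsto x+1$, and let $z_1,\ldots,z_k$ act as arbitrary maps.
\begin{enumerate}
\item[(i)] If all $z_j$ are bijections, with signs $\xi_j$, then $W_P$ acts as $x\mapsto x+P(\xi_1,\ldots,\xi_k)$.
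\item[(ii)] Otherwise $W_P$ acts as a constant map, whose value depends only on the last $z_j$ that is not a bijection.
\end{enumerate}
\end{lemma}

\begin{proof}
Over $\F_3$ we can write $P(\xi)=\sum_{A\subset[k]}c_A\prod_{j\in A}\xi_j$ with $c_A\in\{0,1,2\}$. Let $z_A$ be the concatenation of the $z_j$ with $j\in A$, and set
\[
W_P=\prod_{A\subset[k]}(z_A^5\,\alpha\,z_A)^{c_A}\ \cdot\ \prod_{j=1}^k\big(z_j^6\,\alpha\,z_j^6\,\alpha^2z_j^6\big).
\]
The sixth power of a permutation of $\F_3$ is the identity. So in case (i), the word $z_A^5\alpha z_A$ acts as translation by $\prod_{j\in A}\xi_j$. Also, the $j$th factor of the second product acts as the identity whenever $z_j$ is a bijection. This proves (i).

If $z$ is not a bijection, then $z^6$ is idempotent and is not the identity. Either it is constant, or it sends one point $x$ to $x+d$, with $d=\pm1$, and fixes the other two. In the latter case $z^6\alpha^{-d}$ has image $\{x,x+d\}$, so $z^6\alpha^{-d}z^6$ is constant. In both cases $z^6\alpha z^6\alpha^2z^6$ is constant. This proves (ii).
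\end{proof}

\subsection{The distribution}

List all predicates as $P_1,P_2,\ldots$ in order of non-decreasing arity. Let $N=\lfloor n^{1/7}\rfloor$ and $K=\lceil\log\log n\rceil$. A \emph{block} is a triple $(T,P,j)$, where $T\le N$ is a power of two, $P\in\{P_1,\ldots,P_K\}$ and $j\in[K]$. There are $O(K^2\log n)$ blocks.

Assign to each block its own $T+N+3$ of the words $y_1,\ldots,y_I$ from~\eqref{eq:virtual}. For large $n$ there are enough words to do so. Within a block, call them
\[
h_1,\ldots,h_T,\quad f,\quad \alpha,\quad \omega,\quad z_1,\ldots,z_N,
\]
and let $\rho=h_1\cdots h_T\,f\,h_1\cdots h_T$. To sample from $\mu_n$, choose a uniform block $(T,P,j)$ and a uniform tuple $S=(i_1,\ldots,i_k)$ of distinct elements of $[N]$, where $k$ is the arity of $P$. Output the word
\begin{equation}\label{eq:word}
y_0\ \rho\ W_P(\alpha\rho,\,z_{i_1}\rho,\ldots,z_{i_k}\rho)\ \omega .
\end{equation}
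It has length $O(n^4)$, and its law does not involve the automaton.

In the \emph{ideal model} we label~\eqref{eq:word} using the objects of Proposition~\ref{prop:virtual}. We start at $s_0$ after reading $y_0$, let each $y_i$ act as $f_i$, and finally apply independent uniform labels $B$. By that proposition, the ideal model can be coupled with $Q(n,r)$ so that whp they agree on every word in the support of $\mu_n$. We work in the ideal model for the rest of the section.

Call a block \emph{good} if the following three conditions hold.
\begin{enumerate}
\item[(a)] The set $Z=R\rho$ has three points, each of $\nu\rho$-mass at least $c_0$.
\item[(b)] The map $\alpha\rho$ acts on $Z$ as a $3$-cycle. We then identify $Z$ with $\F_3$, so that $s_0\rho=0$ and $\alpha\rho$ acts as $x\mapsto x+1$.
\item[(c)] With this identification, $B(0\omega)=0$ and $B(1\omega)=1$.
\end{enumerate}

\begin{lemma}\label{lem:good}
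For every fixed predicate $P$, whp some block with predicate $P$ is good.
\end{lemma}

\begin{proof}
Given $\nu$, the mass $\nu(B^{-1}(1))$ has mean $1/2$ and variance $\kappa(\nu)/4$. So whp it lies in $[1/3,2/3]$ and~\eqref{eq:small} holds. Condition on such $(R,\nu,s_0,B)$. Since $\kappa(\nu)\ge1/|R|\ge1/N$, some power of two $T\le N$ satisfies the hypothesis of Lemma~\ref{lem:three}. The $K$ blocks with this $T$ and with predicate $P$ use disjoint sets of maps. They are therefore good independently, each with probability at least $c_0\cdot c_0^3\cdot1/9$.
\end{proof}

Goodness does not involve the maps $z_i$. In a good block, the restrictions of $z_1\rho,\ldots,z_N\rho$ to $Z$ are thus independent $\nu\rho$-maps. Call $i$ \emph{active} if $z_i\rho$ is a bijection of $Z$. Each bijection has the same probability $\prod_{x\in Z}(\nu\rho)(x)\ge c_0^3$. Hence whp at least $c_0^3N$ indices are active. Moreover, the signs $\xi_i$ of the active indices are independent and uniform, even after conditioning on the inactive maps and on all other blocks.

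Call a tuple $S$ active if all its entries are. By Lemma~\ref{lem:gadget}, the word~\eqref{eq:word} has label $P(\xi_S)$ when $S$ is active. The label of every other word in the support of $\mu_n$ can be computed without knowing $\xi$.

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Suppose that $\cA$ runs in time $n^C$, where $C\ge1$, and that for infinitely many $n$ its error is at most $1/\log^2n$ with probability at least $\delta>0$. The same then holds in the ideal model, with $\delta-o(1)$ in place of $\delta$. Let $P$ be given by Assumption~\ref{ass:prg} with $t=7C+1$, and let $g=\lceil10/\delta\rceil$. We construct a distinguisher for instances with $gN$ variables.

Split the variables into $g$ groups of size $N$. For each group, keep the labelled tuples of the instance that lie inside it. Since $g$ and the arity of $P$ are constants, whp each group has at least $2n^C$ tuples, for every $n$ with $\lfloor n^{1/7}\rfloor=N$. For each such $n$ and each group, identify the group with $[N]$ and perform the following trial.

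\begin{enumerate}
\item Sample the ideal model and select the first good block with predicate $P$. Stop if there is none.
\item Run $\cA$ on examples from $\mu_n$. Whenever an example comes from the selected block, take $S$ to be the next of the first $n^C$ tuples of the group. If $S$ is active, use its label in the instance. Label all other examples using the ideal model.
\item Keep the active tuples among the next $n^C$ tuples of the group. The trial \emph{succeeds} if there are at least $N$ of them, and the hypothesis of $\cA$, evaluated on the corresponding words~\eqref{eq:word}, predicts at least $3/4$ of their labels.
\end{enumerate}
The distinguisher accepts if some trial succeeds. It runs in time polynomial in $N$.

Suppose that the labels in the instance are fair bits. Those used in step (3) are independent of the hypothesis, so each trial succeeds with probability at most $e^{-N/8}$. The distinguisher accepts with probability $o(1)$.

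Suppose instead that the labels are $P(\xi_S)$. Then step (2) simulates the ideal model exactly, with the signs of the active indices replaced by the independent uniform variables of the group. Whp the active words of the selected block have $\mu_n$-mass $\Omega(1/(K^2\log n))$. A hypothesis of error at most $1/\log^2n$ therefore errs on a fraction $o(1)$ of them. So for infinitely many $n$, each trial succeeds with probability at least $\delta/2$. Given the numbers of tuples in the groups, the $g$ trials for this $n$ are independent. The distinguisher thus accepts with probability at least $1-e^{-5}-o(1)$, contrary to Assumption~\ref{ass:prg}.
\end{proof}

\section{Keys of Linear Length}\label{sec:key}

Proposition~\ref{prop:couple} hides an automaton with $n^{1/10}$ states. We now hide a number of bits that is linear in $n$.

\begin{proposition}\label{prop:key}
For every $\eta>0$ there is $c_1>0$ such that the following holds for large $n$, with $N=\lfloor c_1n\rfloor$. One can sample in polynomial time a map $\psi$ from circuits on $N$ inputs to words such that, for every $\xi\in\{0,1\}^N$, there is a coupling of $\psi$ and $Q=Q(n,r)$ with
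\[
\Pr\big(Q[\psi(C)]=C(\xi)\text{ for all circuits }C\big)\ge1-\eta .
\]
The law of $\psi$ does not depend on $\xi$. If $C$ has depth $d$, then $\psi(C)$ has length $O(4^d\log n)$ and can be computed in time polynomial in $n$, $|C|$ and $4^d$.
\end{proposition}

\subsection{Finding many switches}

Let $M$ have five states, on which $a$ and $b$ act as generators of $S_5$. Give its initial state the label $0$ and the others the label $1$. Sample $u$, $\iota$ and the planted automaton $Q^*$ as in Section~\ref{sec:plant}, with $k=5$. Here $L$ and $v$ are of order $\log n$. Let $S$ be the $5$-tuple of planted hubs. For $1\le j<L$, let $E_j$ be the image of $S$ under the first $j$ letters of $u_a$. These are disjoint tuples of distinct states.

Let $\sigma\in\{a,b\}$ differ from the second letter of $u_a$, so that the $\sigma$-transitions from $E_1$ are not planted. Fix a small $\eps>0$, and choose $D$ with $\eps n/2<2^D\le\eps n$. For a word $w$, let $T_w=E_1\sigma w$.

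We reveal in breadth-first order the tuples $T_w$ with $w\in\{a,b\}^*$ and $|w|\le D$, and then the tuples $T_{wa}$ with $|w|=D$. A tuple is \emph{fresh} if its five states are distinct, lie outside the planted copy and have not appeared earlier. We reveal only the root and the children of fresh tuples; unrevealed tuples are not fresh. Let $X$ consist of the planted states and all revealed states, so $|X|\le16\eps n$ for large $n$.

A revealed tuple at level $j$ fails to be fresh with conditional probability $O((v+2^j)/n)$. Summing over levels, for each $w\in\{a,b\}^D$ we get
\begin{equation}\label{eq:fresh}
\Pr(T_{wa}\text{ is fresh})\ge1-O(\eps).
\end{equation}
Here and below the implicit constants are absolute. Let $t=\lceil6\log_2n\rceil$. Call $w\in\{a,b\}^D$ \emph{useful} if $T_{wa}$ is fresh and some $y\in\{a,b\}^t$ maps it, as a set, onto some $E_j$, with all intermediate states outside $X$.

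\begin{lemma}\label{lem:return}
For small enough $\eps$ and large $n$, each $w\in\{a,b\}^D$ is useful with probability at least $1-O(\eps)$.
\end{lemma}

\begin{proof}
Condition on the exploration, and suppose that $T_{wa}$ is fresh. The transitions leaving $T_{wa}$ and leaving $[n]\setminus X$ are still independent and uniform. Put $n'=n-|X|$ and $\beta=n/n'=1+O(\eps)$. We take $\eps$ small enough that $\beta^{5t}\le n^{1/3}$.

Let $A_{y,j}$ be the event that $T_{wa}y=E_j$ as tuples, and that the $5(t-1)$ intermediate states are distinct and lie outside $X$. It has probability
\[
p=(n')_{5(t-1)}\,n^{-5t}=(1+o(1))\,\beta^{-5(t-1)}n^{-5}.
\]
If $Y$ counts the pairs $(y,j)$ for which it occurs, then $\E Y=(L-1)2^tp\to\infty$. The terms with $y=y'$ contribute $\E Y$ to $\E Y^2$.

Now let $y\ne y'$, and let $i$ and $i'$ be the lengths of their longest common prefix and suffix. As in Lemma~\ref{lem:quiet}, we bound $\Pr(A_{y,j}\cap A_{y',j'})/p^2$ by summing over the overlaps of the two systems of paths. Up to a factor $1+o(1)$, an overlap has weight $n$ for each common transition and $1/n'$ for each common intermediate state. Its components are paths, and none is a whole path of length $t$ because $y\ne y'$. They are of three kinds.
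\begin{itemize}
\item Five components start in $T_{wa}$. Each is forced to have $i$ edges, and has weight $\beta^i$.
\item If $j=j'$, five components end in $E_j$. Each has at most $i'+1$ possible lengths, and weight at most $\beta^{i'}$.
\item The others contain only intermediate states. There are $O(t^3)$ possible such components, each of weight at most $\beta^t/n'\le n^{-1/2}$. Summing over all sets of them gives a factor $1+o(1)$.
\end{itemize}
Therefore
\[
\Pr(A_{y,j}\cap A_{y',j'})\le(1+o(1))\,p^2\beta^{5i}\Big(1+\mathbf 1_{j=j'}(i'+1)^5\beta^{5i'}\Big).
\]
For independent uniform $y$ and $y'$, both $i$ and $i'$ are at least $x$ with probability at most $2^{-x}$. So $\beta^{5i}$ has mean $1+O(\eps)$, and $\beta^{5i}(i'+1)^5\beta^{5i'}$ has bounded mean by the Cauchy--Schwarz inequality. It follows that
\[
\E Y^2\le\big(1+O(\eps)+O(1/L)+o(1)\big)(\E Y)^2 .
\]
Hence $\Pr(Y>0)\ge1-O(\eps)$, and~\eqref{eq:fresh} completes the proof.
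\end{proof}

\subsection{Hiding the key}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Let $c_1=\eps/4$. If $\eps$ is small enough, then by Lemma~\ref{lem:return} and Markov's inequality there are at least $2^{D-1}\ge N$ useful words with probability at least $1-\eta/2$. If there are fewer than $N$, let $\psi$ always return the empty word. Otherwise let $w_1,\ldots,w_N$ be the first $N$ useful words. For $w_i$, take the lexicographically first pair $(y,j)$ that witnesses its usefulness. All of these can be found in polynomial time by dynamic programming over $5$-sets of states. Put
\[
z_i=a\,\sigma\,w_i\,a\,y\,u_a^{(j)},
\]
where $u_a^{(j)}$ is $u_a$ with its first $j$ letters removed. The word $z_i$ has length $O(\log n)$. It carries $S$ through $E_1$, $T_{w_i}$, $T_{w_ia}$ and $E_j$ back to $S$, and so induces a permutation $\pi_i\in S_5$.

We claim that, given $u$ and $z_1,\ldots,z_N$, the $\pi_i$ are independent and uniform. For each fresh $T_w$ with $|w|=D$, call the five $a$-transitions leaving $T_w$ a \emph{switch}. Given the exploration up to level $D$, the switches are disjoint and their heads are independent and uniform. So permuting the heads within each switch, independently and uniformly, preserves the law of $(u,\iota,Q^*)$. This operation does not change $X$, the underlying sets of the tuples $T_{wa}$, or their freshness. Nor does it change any transition used in the definition of usefulness. Hence it does not change the useful words or the $z_i$. The five paths followed from $S$ under $z_i$ cross the switch of $w_i$ once, and cross no other switch. The claim follows.

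For each $\tau\in S_5$, fix a product $g(\tau)$ of boundedly many words $u_a,u_b$ that acts on $S$ as $\tau$. Given $\xi$, set
\[
\tau_i=\pi_i^{-1}\gamma^{\xi_i},\qquad \tilde z_i=z_i\,g(\tau_i),
\]
where $\gamma$ is the $5$-cycle of Fact~\ref{fact:bar}. Then $\tilde z_i$ acts on $S$ as $\gamma^{\xi_i}$. By the claim, the $\tau_i$ are independent and uniform given $u$ and the $z_i$. So the law of $(u,\tilde z_1,\ldots,\tilde z_N)$ does not depend on $\xi$, and we can sample from it by running the construction with $\xi=0$.

For a circuit $C$, take the product given by Fact~\ref{fact:bar}. Replace each constant $\tau$ by $g(\tau)$ and each $\gamma^{\xi_i}$ by $\tilde z_i$, and put $u_0$ in front. This defines $\psi(C)$. Since $\gamma$ has no fixed point, $Q^*[\psi(C)]=C(\xi)$. Finally, Lemma~\ref{lem:quiet} couples $Q^*$ with $Q(n,r)$ so that they agree whp.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sq}]
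Apply Proposition~\ref{prop:key} with $\eta=\delta/2$, and set $c=c_1/4$ and $\tau=2^{-cn}$. For $x\in\{0,1\}^N$, let $C_x$ compute $\sum_ix_i\xi_i$ modulo $2$ in depth $2\log_2N+O(1)$. The words $\psi(C_x)$ have length $O(n^4\log n)\le n^5$. Let $\mu$ be the law of $\psi(C_x)$ for uniform $x$, and choose $\xi$ uniformly and independently of $\psi$.

Suppose that $\cA$ succeeds under every law on words of length at most $n^5$, for more than a fraction $\delta$ of all automata. Run it on the labelled words $(\psi(C_x),C_x(\xi))$. By the coupling, it achieves error at most $1/2-\tau$ with probability at least $\delta/4$, whichever valid answers it receives.

We conclude with the usual argument for parities~\cite{Kearns}. Fix $\psi$ and the random choices of $\cA$. Write a query as $\chi(\psi(C_x),y)=\chi_0(x)+(-1)^y\chi_1(x)$, where $|\chi_1|\le1$. Its true mean is $\E\chi_0+\widehat{\chi_1}(\xi)$, where $\widehat{\chi_1}$ is the Fourier transform on $\{0,1\}^N$. Answer $\E\chi_0$ whenever this is valid. By Parseval's identity, it is valid for all but at most $\tau^{-2}$ keys. The run in which every query receives this answer does not depend on $\xi$. Again by Parseval's identity, its hypothesis has error at most $1/2-\tau$ for at most $\tau^{-2}$ keys. So the probability of success is at most
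\[
(2^{cn}+1)\,\tau^{-2}\,2^{-N}=o(1),
\]
a contradiction.
\end{proof}

\end{document}
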